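\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\pid}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator{\PrePer}{PrePer}
\DeclareMathOperator{\SL}{SL}
\numberwithin{equation}{section}

\title[At most $d+O(|S|^2)$ preperiodic points]{Rational functions over a number field have at most $d+O(|S|^2)$ rational preperiodic points}
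\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a rational function of degree $d\geq 2$ over a number field $K$, with potentially good reduction outside a finite set of places $S$ containing the archimedean ones, has at most $d+C|S|^2$ preperiodic points in $\PP^1(K)$. The constant $C$ is absolute and effective. This improves a bound of Canci, Troncoso and Vishkautsan that is quadratic in $d$ and exponential in $|S|$. A second result is independent of the degree: if there are more than $C|S|^4$ rational preperiodic points, then at all but $C|S|^2$ of them the function agrees with a constant or a M\"obius transformation. The coefficient of $d$ is optimal, and so is the exponent of $|S|$ in the analogous bound for global function fields.
\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to establish the following bound.

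\begin{theorem}\label{thm:main}
There is an absolute, effectively computable constant $C$ with the following property. Suppose that $\phi\colon\PP^1\to\PP^1$ has degree $d\geq2$, is defined over a number field $K$, and has potentially good reduction outside a finite set $S$ of places that includes the archimedean places. Then the number of $K$-rational preperiodic points of $\phi$ is at most
\[ d+C|S|^2. \]
\end{theorem}

Nothing is assumed about the cycles of $\phi$, and $C$ does not depend on $K$. The coefficient of $d$ cannot be lowered, since $z+(z-1)\cdots(z-d)$ has good reduction at every prime and has $d+1$ fixed points in $\PP^1(\QQ)$.

Write $\phi^j$ for the $j$-th iterate of $\phi$. A point $x$ is \emph{periodic} if $\phi^j(x)=x$ for some $j\geq1$, and \emph{preperiodic} if its forward orbit is finite. The preperiodic points that are not periodic are the \emph{tail} points. The corresponding subsets of $\PP^1(K)$ are written $\Per(\phi,K)$, $\PrePer(\phi,K)$ and $\Tail(\phi,K)$. They are finite by Northcott's theorem \cite{Nor}, and Morton and Silverman \cite{MS94} predicted much more. In dimension one their conjecture reads as follows.

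\begin{conj}[Uniform Boundedness Conjecture]
The cardinality of $\PrePer(\phi,K)$ is bounded in terms of $d$ and $[K:\QQ]$.
\end{conj}

This remains open; for recent progress on $z^d+c$ over a fixed field, see Zhang \cite{Zha}. For general maps one allows the bound to depend on the number of bad places. The map $\phi$ has \emph{good reduction} at a prime $\pid$ if it is given by two forms with $\pid$-integral coefficients whose resultant is a $\pid$-unit. It has \emph{potentially good reduction} if this holds after a conjugation over an algebraic closure of $K_\pid$.

Bounds based on $S$-unit equations were found by Canci and Paladino \cite{CP}, Canci and Vishkautsan \cite{CV} and Troncoso \cite{Tro}, among others. Our starting point is the theorem of Canci, Troncoso and Vishkautsan \cite{CTV}. For maps with good reduction outside $S$, they bound $|\PrePer(\phi,K)|$ by a quadratic polynomial in $d$, and by a linear one when there is a rational cycle of length at least two. The coefficients of both polynomials are exponential in $|S|$.

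A second line of work uses potential theory at the bad places. For polynomials, Benedetto \cite{Ben} obtained a bound of order $|S|\log|S|$, with a constant of size about $d^2/\log d$. Yap \cite{Yap}, building on Baker \cite{Bak}, extended the order $|S|\log|S|$ to all rational functions, with an ineffective constant depending on $d$. When $d$ is fixed and $|S|$ tends to infinity, these two bounds grow more slowly than ours. The point of Theorem~\ref{thm:main} is that it controls both parameters at once: the main term in $d$ is sharp, and $|S|$ enters only through an additive term of polynomial size.

We also show that a large set of preperiodic points can arise in only two ways. The bounds here do not involve $d$.

\begin{theorem}\label{thm:structure}
The constant $C$ can be chosen so that the following also holds for all $K$, $S$ and $\phi$ as in Theorem~\ref{thm:main}. If $|\PrePer(\phi,K)|>C|S|^4$, then there is a map $\psi$ over $K$, either constant or of degree one, such that $\phi(x)=\psi(x)$ for all but at most $C|S|^2$ points $x\in\PrePer(\phi,K)$.
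\end{theorem}

In Section~\ref{sec:appendix} we show that the term $C|S|^2$ in Theorem~\ref{thm:main} cannot be replaced by $o(|S|\log|S|)$. We do not determine the true order between these two. We do show that the proof carries over to global function fields and that the exponent $2$ is optimal there.

The proofs do not use $S$-unit equations. If $\phi$ cannot be interpolated on its preperiodic points by a function of small degree, then the determinant of the classical Cauchy interpolation problem is nonzero. By the product formula, congruences between the points at primes outside $S$ then account for very little of their height, unless their images have much larger height (Proposition~\ref{prop:det}). We play this against three ``$n$-point lemmas'' which, like those of \cite{CTV}, do not involve $\phi$. Lemma A says that for a set of sufficiently many points, of the order of $|S|^2$, the primes outside $S$ carry a proportion $\gg1/|S|$ of the height. Lemma B says that two sets of $n$ points that stay disjoint modulo all primes outside $S$ have $n\ll|S|^2$. Lemma C controls the points of largest height in a set. Section~\ref{sec:bounds} uses the dynamics to bound the heights of the images.

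Lemma B is a two-set version, over number fields, of the recent result that the pairwise sums of $n$ positive integers have $\gg\sqrt n$ prime factors in total. That result sharpens a theorem of Erd\H{o}s and Tur\'an \cite{ET}; it was found by the model GPT-6 Astra and is reported in \cite[B.3]{AB}. Our use of the positivity of local kernels in Lemmas A and B is inspired by it. Applying the product formula to Vandermonde-type determinants follows \cite{Ben} and \cite{Bak}. At the archimedean places we use the conformal barycentre of \cite{DE}, and a regularization of the energy in the spirit of \cite{FRL}.

\section{Preliminaries}

The following notation is fixed throughout.

\begin{notation}\quad

$K$ is a number field and $D=[K:\QQ]$.

$M_K$ consists of one absolute value for each embedding $K\to\CC$ and of the absolute value $N(\pid)^{-v_\pid(\cdot)}$ for each prime $\pid$. Thus $\prod_{v\in M_K}|\alpha|_v=1$ for $\alpha\in K^*$.

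$S$ is regarded as a subset of $M_K$, and $s$ is the cardinality of this subset. Complex places are now counted twice, so $s$ is at most twice the number $|S|$ of the introduction.

$\eps_v=1$ if $v$ is archimedean and $\eps_v=0$ otherwise, so $\sum_v\eps_v=D$.

$\CC_v$ is the completion of an algebraic closure of $K_v$.

$\Phi=(\Phi_0,\Phi_1)$ is a pair of coprime forms of degree $d$ over $K$ defining $\phi$.

$x\wedge y=x_0y_1-x_1y_0$. We use the same letter for a point of $\PP^1$ and a vector representing it.

The constants implied by $\ll$ and $O(\cdot)$ are absolute and effective, as are the positive integers $C_1,C_2,\dots$.
\end{notation}

We shall need the logarithmic distance in coordinates that vary with the place.

\begin{definition}
A \emph{frame} at $v$ is a matrix $\gamma_v\in\SL_2(\CC_v)$. Given a frame, $\|x\|_v$ is the Euclidean norm of $\gamma_vx$ if $v$ is archimedean, and its maximum norm otherwise. The \emph{logarithmic distance} between distinct points is
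\[ \delta_v(x,y)=\log\frac{\|x\|_v\|y\|_v}{|x\wedge y|_v}\geq0. \]
\end{definition}

Since $e^{-\delta_v}$ is the chordal metric, which is an ultrametric at finite places,
\begin{equation}\label{eq:triangle}
\delta_v(x,z)\geq\min\{\delta_v(x,y),\delta_v(y,z)\}-\eps_v.
\end{equation}

For $v\notin S$ we fix, once and for all, a frame such that $\gamma_v\Phi\gamma_v^{-1}$ defines a map with good reduction, taking $\gamma_v=1$ for almost all $v$. The same frames serve for all iterates of $\phi$. If $\Phi$ is scaled over $\CC_v$ so that the largest coefficient of $\gamma_v\Phi\gamma_v^{-1}$ has absolute value $1$, then
\begin{equation}\label{eq:good}
\|\Phi(x)\|_v=\|x\|_v^d\qquad(v\notin S).
\end{equation}
A \emph{system of frames} is a choice of frames at the remaining $v\in S$. It defines a height $h(x)=\sum_v\log\|x\|_v$ on $\PP^1(K)$, and the product formula gives
\begin{equation}\label{eq:product}
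\sum_{v\in M_K}\delta_v(x,y)=h(x)+h(y)\qquad(x\neq y).
\end{equation}
Put $h^+=\max\{h,0\}$. For a finite set $Z\subset\PP^1(K)$ write $h(Z)=\sum_{x\in Z}h(x)$ and $|h|(Z)=\sum_{x\in Z}|h(x)|$. By \eqref{eq:product}, if one point has height $-c<0$ then all others have height at least $c$. Hence
\begin{equation}\label{eq:abs}
|h|(Z)\leq3h(Z)\qquad\text{if }|Z|\geq3.
\end{equation}

For $f\colon Z\to\RR$ define, with sums over ordered pairs in $Z$,
\[ E_v(f)=\sum_{x\neq y}f(x)f(y)\delta_v(x,y),\qquad E_v(Z)=\sum_{x\neq y}\delta_v(x,y). \]
From \eqref{eq:product} we get
\begin{equation}\label{eq:energy}
\sum_vE_v(f)=2\Big(\sum_Zf\Big)\Big(\sum_Zfh\Big)-2\sum_Zf^2h,\qquad
\sum_vE_v(Z)=2(|Z|-1)h(Z).
\end{equation}
The congruences outside $S$ are measured by
\[ \Delta(A,B)=\sum_{\substack{x\in A,\ y\in B\\x\neq y}}\ \sum_{v\notin S}\delta_v(x,y),\qquad \Delta(Z)=\Delta(Z,Z). \]
These quantities do not depend on the system of frames.

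We first choose frames adapted to a given set.

\begin{lemma}\label{lem:balanced}
Let $Z\subset\PP^1(K)$ have $N\geq48$ points and let $v\in S$. There are a frame at $v$ minimizing $\sum_{x\in Z}\log\|x\|_v$ and a function $f\colon Z\to[-1,1]$ such that, in this frame,
\[ \sum_Zf=0\qquad\text{and}\qquad E_v(f)\geq\tfrac1{24}E_v(Z). \]
If $v$ is archimedean, then moreover $E_v(Z)\geq N(N-2)/4$.
\end{lemma}

\begin{proof}
\textbf{Case 1: $v$ is finite.} Take an affine coordinate in which $\infty\notin Z$. Consider the closed discs centred in $Z$ whose radius is the distance between two points of $Z$. Among those containing more than $N/2$ points of $Z$, take one of least radius, and choose a frame carrying it to the unit disc. Then no residue class of $\PP^1(\CC_v)$ contains more than $N/2$ points of $Z$.

List $Z$ class by class, and let $\pi$ be the cyclic shift of the list by $\lfloor N/2\rfloor$. The points $x$ and $\pi x$ lie in different classes. So the inequality $\|x\|_v\|\pi x\|_v\geq|x\wedge\pi x|_v$, valid in every frame, is an equality in ours. Multiplying over $x$ proves minimality.

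Add classes one at a time until their union $Y$ has at least $N/4$ points of $Z$. Then $Y'=Z\setminus Y$ also has at least $N/4$ points. Put $f=|Y'|/N$ on $Y$ and $f=-|Y|/N$ on $Y'$. As $\delta_v$ vanishes on $Y\times Y'$, we have $E_v(f)\geq E_v(Z)/16$.

\textbf{Case 2: $v$ is archimedean.} Write a frame as $u\operatorname{diag}(e^\tau,e^{-\tau})u'$ with $u,u'$ unitary and $\tau\geq0$. For all but at most one $x\in Z$, the first coordinate of $u'x$ is bounded away from $0$, uniformly in $u'$. Thus $\sum\log\|x\|_v-(N-2)\tau$ is bounded below, and a minimizing frame $\gamma_v$ exists.

Scale $x$ so that $\gamma_vx=(z_0,z_1)$ is a unit vector, and let
\[ \xi_x=(2\operatorname{Re}z_0\bar z_1,\ 2\operatorname{Im}z_0\bar z_1,\ |z_0|^2-|z_1|^2) \]
be the corresponding point of the unit sphere in $\RR^3$. In any frame,
\begin{equation}\label{eq:theta}
\delta_v(x,y)=\vartheta(\xi_x\cdot\xi_y),\qquad\text{where }\ \vartheta(t)=\tfrac12\log\frac2{1-t}.
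\end{equation}
Differentiating along $\exp(\tau H)\gamma_v$, for $H$ Hermitian of trace zero, shows that $\sum\xi_x=0$ in the minimizing frame. The matrix $\sum\xi_x\xi_x^{T}$ has size $3$ and trace $N$. Hence, summing over all pairs including the diagonal,
\begin{equation}\label{eq:moments}
\sum_{x,y}\xi_x\cdot\xi_y=0,\qquad\sum_{x,y}(\xi_x\cdot\xi_y)^2\geq N^2/3.
\end{equation}
On $[-1,1)$ we have $\vartheta'\geq1/4$. So $\vartheta(t)\geq(1+t)/4$, which gives $E_v(Z)\geq N(N-2)/4$. For the same reason,
\[ (t-\tfrac18)\vartheta(t)\geq p(t):=\tfrac14(t-\tfrac18)^2+\vartheta(\tfrac18)(t-\tfrac18). \]
Since $\vartheta(1/8)<1/2$ and $p(1)<1$, \eqref{eq:moments} gives
$\sum_{x\neq y}p(\xi_x\cdot\xi_y)\geq N^2/12-N^2/16-N\geq0$.
Therefore $\sum_{x\neq y}(\xi_x\cdot\xi_y)\delta_v(x,y)\geq E_v(Z)/8$, and one of the three coordinates of $\xi_x$ is the required function $f$.
\end{proof}

\begin{definition}
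A system of frames given by Lemma~\ref{lem:balanced} at every $v\in S$ is \emph{balanced} for $Z$. We write $\mu(Z)$ for the value of $h(Z)$ in such a system. It is the minimum of $h(Z)$ over all systems.
\end{definition}

By \eqref{eq:energy} and the last assertion of the lemma,
\begin{equation}\label{eq:mu}
\mu(Z)\geq D|Z|/10>0.
\end{equation}
Also, $\mu(Z_0)\leq\mu(Z)$ whenever $Z_0\subset Z$ and $|Z\setminus Z_0|\geq3$, because $h(Z\setminus Z_0)\geq0$.

\begin{lemma}\label{lem:compare}
Let $h,h'$ be the heights of two systems of frames, and let $T\subset\PP^1(K)$ have three points. Then $|h'(x)-h(x)|\leq D+3h(T)+3h'(T)$ for all $x\in\PP^1(K)$.
\end{lemma}

\begin{proof}
Let $T=\{a,b,c\}$ and $v\in S$. Put $u(x)=\log\|x\|'_v-\log\|x\|_v$, and let $\tau_v$ be the sum of $\delta_v+\delta'_v$ over the three unordered pairs in $T$. Solving the three equations $u(y)+u(z)=\delta'_v(y,z)-\delta_v(y,z)$ gives $|u|\leq\tau_v/2$ on $T$. The identity $(a\wedge b)x=(x\wedge b)a+(a\wedge x)b$ then yields
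\[ u(x)\leq\eps_v+\delta_v(a,b)+\max\{u(a),u(b)\}\leq\eps_v+\tfrac32\tau_v. \]
By \eqref{eq:product}, $\sum_{v\in S}\tau_v\leq2h(T)+2h'(T)$. Sum over $v\in S$, and then exchange $h$ and $h'$.
\end{proof}

The next two lemmas hold in any system of frames and for any $v$.

\begin{lemma}\label{lem:chain}
If $A\subset\PP^1(K)$ is finite and $y\in\PP^1(K)\setminus A$, then
\begin{equation}\label{eq:chain}
\sum_{x\in A}\delta_v(y,x)\leq|h(y)|+2|h|(A)+\eps_v|A|.
\end{equation}
If moreover $|A|\geq2s$, then
\begin{equation}\label{eq:onepoint}
|A|\,h^+(y)\ll\Delta(\{y\},A)+s|h|(A)+D|A|.
\end{equation}
\end{lemma}

\begin{proof}
List $A$ as $x_1,x_2,\dots$ with $\delta_v(y,x_i)$ nonincreasing, and put $x_0=y$. By \eqref{eq:triangle} and \eqref{eq:product},
\[ \delta_v(y,x_i)\leq\delta_v(x_{i-1},x_i)+\eps_v\leq h(x_{i-1})+h(x_i)+\eps_v. \]
This proves \eqref{eq:chain}. Summing over $v\in S$ and using \eqref{eq:product} again gives
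\[ |A|h(y)+h(A)\leq\Delta(\{y\},A)+s|h(y)|+2s|h|(A)+D|A|, \]
and \eqref{eq:onepoint} follows.
\end{proof}

\begin{lemma}\label{lem:positive}
Let $Z\subset\PP^1(K)$ have $N\geq2$ points, and put $\rho_v(x)=\max_{y\in Z\setminus\{x\}}\delta_v(x,y)$.
\begin{enumerate}
\item For every $f\colon Z\to\RR$ we have $E_v(f)\geq-\sum_{x\in Z}f(x)^2\big(\rho_v(x)+\eps_v(2+\log N)\big)$.
\item If $W\subset Z$ consists of $m$ points with the largest values of $|h|$, then $\sum_{x\in W}\rho_v(x)\leq3|h|(W)+\eps_vm$.
\end{enumerate}
In particular, if $|f|\leq1$ then
\begin{equation}\label{eq:beta}
E_v(f)\geq-\beta_v(Z),\qquad\text{where }\ \beta_v(Z)=3|h|(Z)+\eps_vN(3+\log N).
\end{equation}
\end{lemma}

\begin{proof}
(1) Suppose that $v$ is finite, and complete the matrix $(\delta_v(x,y))$ with the diagonal entries $\rho_v(x)$. For $t\geq0$, the pairs whose entry exceeds $t$ form an equivalence relation on $\{x:\rho_v(x)>t\}$. The indicator matrix of this relation is positive semidefinite. Integrating over $t$ shows that the completed matrix is positive semidefinite, as required.

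Suppose that $v$ is archimedean. Use \eqref{eq:theta} and put $r_x=1-e^{-2\rho_v(x)}/N$. The Taylor coefficients of $\vartheta$ at $0$ are nonnegative, so by the Schur product theorem the matrix $\big(\vartheta(r_xr_y\,\xi_x\cdot\xi_y)\big)$ is positive semidefinite. Its diagonal entries are at most $\vartheta(r_x)=\rho_v(x)+\frac12\log2N$. For $x\neq y$ and $t=\xi_x\cdot\xi_y$,
\[ |t-r_xr_yt|\leq(1-r_x)+(1-r_y)\leq2e^{-2\delta_v(x,y)}/N=(1-t)/N. \]
So the $(x,y)$ entry differs from $\delta_v(x,y)$ by at most $1/N$. The resulting error in the quadratic form is at most $(\sum|f|)^2/N\leq\sum f^2$, and (1) follows.

(2) For each $x\in W$ choose $y\in Z$ attaining $\rho_v(x)$. Group the points of $W$ according to $y$ and apply \eqref{eq:chain} to each group. At most $m$ points $y$ occur, so their values $|h(y)|$ add up to at most $|h|(W)$.
\end{proof}

If the frames are balanced for $Z$, then \eqref{eq:abs} and \eqref{eq:mu} give
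\begin{equation}\label{eq:betasum}
\sum_{v\in S}\beta_v(Z)\ll(s+\log N)\mu(Z).
\end{equation}
We shall also use repeatedly that $N\ll s(s+\log N)$ implies $N\ll s^2$, since $\log N\leq\sqrt N$.

\section{Good reduction and the logarithmic distance}

We begin with a version for whole fibres of the inequality of Morton and Silverman \cite[Proposition 5.2]{MS95}. All points in this section are $K$-rational.

\begin{lemma}\label{lem:fibre}
Let $v\notin S$, let $w\neq\phi(y)$, and let $A\subset\phi^{-1}(w)$. Then
\[ \sum_{x\in A}\delta_v(y,x)\leq\delta_v(\phi(y),w). \]
Consequently $\Delta(\{y\},A)\leq h(\phi(y))+h(w)$.
\end{lemma}

\begin{proof}
Work in the coordinates of the frame, with $\Phi$ scaled as in \eqref{eq:good} and all vectors of norm $1$. The form $\Phi(z)\wedge w$ has integral coefficients and is divisible by $\prod_{x\in A}(z\wedge x)$. The quotient is integral by Gauss's lemma. Evaluate at $z=y$ and use $\|\Phi(y)\|_v=1$. The last assertion follows from \eqref{eq:product}.
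\end{proof}

The second part of the next statement is due to Troncoso \cite[Corollary 2.23]{Tro}.

\begin{corollary}\label{cor:fixed}
Let $v\notin S$.
\begin{enumerate}
\item If $\phi(w)=w$ and $\phi(x)\notin\{x,w\}$, then $\delta_v(w,x)\leq\delta_v(x,\phi(x))$.
\item If $x$ is a tail point, and $\phi^j(x)$ and $y$ are distinct fixed points of $\phi^j$ for some $j\geq1$, then $\delta_v(x,y)=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), the lemma gives $\delta_v(w,x)\leq\delta_v(w,\phi(x))$, and we apply \eqref{eq:triangle}. For (2), apply the lemma to $\phi^j$ with $w=\phi^j(x)$ and $A=\{x,w\}$. It gives $\delta_v(y,x)+\delta_v(y,w)\leq\delta_v(y,w)$.
\end{proof}

We now introduce the interpolation determinant. Let $k,n\geq1$ and let $a\neq b$ be points. The forms
\[ F(x)=(\Phi(x)\wedge a)^k,\qquad G(x)=(\Phi(x)\wedge b)^k \]
are coprime of degree $kd$. To a point $x$ we attach the row vector
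\[ R(x)=\Big(\big(x_0^ix_1^{n-1-i}F(x)\big)_{0\leq i<n},\ \big(x_0^ix_1^{n-1-i}G(x)\big)_{0\leq i<n}\Big)\in K^{2n}. \]
Call a set of points \emph{independent} if its rows are linearly independent.

\begin{lemma}\label{lem:independent}
Every set of $n$ points is independent. An independent set has at most $n$ points in each fibre of $\phi$. If $n=kd$, then every set of $2n$ points is independent.
\end{lemma}

\begin{proof}
Given $n$ points, some linear combination of $F$ and $G$ vanishes at none of them. The same combination of the two blocks of columns is a Vandermonde matrix with rescaled rows. On a fibre of $\phi$ the ratio $[F(x):G(x)]$ is constant, so the rows lie in a subspace of dimension $n$. Finally, let $n=kd$ and let $U_0,U_1$ be forms of degree $n-1$, not both zero. Then $U_0F+U_1G$ is nonzero by coprimality. It has degree $2n-1$, so it cannot vanish at $2n$ points.
\end{proof}

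\begin{proposition}\label{prop:det}
Let $Z$ be an independent set of $2n$ points. In every system of frames,
\[ \Delta(Z)\leq4k\sum_{x\in Z}h(\phi(x))+4nk\big(h(a)+h(b)\big)+O\big(s|h|(Z)+Dn\log2n\big). \]
\end{proposition}

\begin{proof}
Let $\mathcal D\in K^*$ be the determinant of the rows $R(x)$, $x\in Z$. For $A\subset Z$ let $V(A)$ be the product of $x\wedge y$ over the unordered pairs in $A$, which is defined up to sign. Put
\[ \Theta_v=\sum_{x\in Z}\big((n-1)\log\|x\|_v+k\log\|\Phi(x)\|_v\big)+nk\big(\log\|a\|_v+\log\|b\|_v\big). \]
The difference $\log|\mathcal D|_v-\Theta_v$ is unchanged if we rescale $\Phi$, $a$, $b$ or any $x\in Z$ over $\CC_v$. To estimate it we may therefore assume that these vectors have norm $1$. Then $\log|V(A)|_v=-E_v(A)/2$.

Let $v\notin S$. Passing to the coordinates of the frame preserves the values $F(x)$ and $G(x)$ and acts on the monomials by a matrix of determinant $1$, so it preserves $\mathcal D$. Scale $\Phi$ as in \eqref{eq:good}, so that $\Theta_v=0$. As a polynomial in the coordinates of the $2n$ points, the determinant has integral coefficients and vanishes when two of the points coincide. By Gauss's lemma it is $V(Z)$ times a polynomial with integral coefficients. Hence
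\begin{equation}\label{eq:detgood}
\log|\mathcal D|_v\leq\Theta_v-\tfrac12E_v(Z).
\end{equation}

Let $v\in S$. Laplace expansion along the first $n$ columns gives
\[ \mathcal D=\sum_{\substack{Z=A\sqcup B\\|A|=n}}\pm V(A)V(B)\prod_{x\in A}F(x)\prod_{x\in B}G(x). \]
In each of these at most $4^n$ terms, the product of the values of $F$ and $G$ has absolute value at most $e^{\Theta_v}$. With $f=\mathbf 1_A-\mathbf 1_B$, \eqref{eq:beta} gives
\[ -\log|V(A)V(B)|_v=\tfrac14\big(E_v(Z)+E_v(f)\big)\geq\tfrac14\big(E_v(Z)-\beta_v(Z)\big). \]
Hence
\begin{equation}\label{eq:detbad}
\log|\mathcal D|_v\leq\Theta_v-\tfrac14E_v(Z)+\tfrac14\beta_v(Z)+\eps_vn\log4.
\end{equation}

Add \eqref{eq:detgood} and \eqref{eq:detbad} over all $v$. By the product formula and \eqref{eq:energy},
\begin{align*}
0\leq{}&(n-1)h(Z)+k\sum_{x\in Z}h(\phi(x))+nk\big(h(a)+h(b)\big)\\
&-(n-\tfrac12)h(Z)-\tfrac14\Delta(Z)+\tfrac14\sum_{v\in S}\beta_v(Z)+Dn\log4.
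\end{align*}
The two multiples of $h(Z)$ add up to $-h(Z)/2\leq0$, and the proposition follows.
\end{proof}

\section{The $n$-point lemmas}

The results of this section concern finite subsets of $\PP^1(K)$. The map $\phi$ plays no role in them.

\begin{lemma}[$n$-Point Lemma A]\label{lem:A}
There is a constant $C_1\geq48$ such that every set $Z$ of $N\geq C_1s^2$ points satisfies
\[ N\mu(Z)\ll s\,\Delta(Z). \]
\end{lemma}

\begin{proof}
Use frames balanced for $Z$ and write $\mu=\mu(Z)$. Fix $v\in S$ and take $f$ from Lemma~\ref{lem:balanced}. By \eqref{eq:energy} and \eqref{eq:abs}, $\sum_{v'}E_{v'}(f)\leq6\mu$. The terms with $v'\notin S$ add up to at least $-\Delta(Z)$. Those with $v'\in S\setminus\{v\}$ are bounded below by \eqref{eq:beta}. So \eqref{eq:betasum} gives
\[ E_v(Z)\leq24E_v(f)\ll\Delta(Z)+(s+\log N)\mu. \]
Summing over $v\in S$, we obtain
\[ 2(N-1)\mu=\Delta(Z)+\sum_{v\in S}E_v(Z)\ll s\Delta(Z)+s(s+\log N)\mu. \]
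Since $s(s+\log N)\leq2N/\sqrt{C_1}$, the last term is absorbed on the left when $C_1$ is large.
\end{proof}

\begin{lemma}[$n$-Point Lemma B]\label{lem:B}
There is a constant $C_2$ such that, if $A$ and $B$ are disjoint sets of $n$ points each and $\Delta(A,B)=0$, then $n<C_2s^2$.
\end{lemma}

\begin{proof}
Let $Z=A\cup B$ and $N=2n$. We may assume $N\geq C_1s^2$. Use frames balanced for $Z$ and put $f=\mathbf 1_A-\mathbf 1_B$. By hypothesis $\sum_{v\notin S}E_v(f)=\Delta(Z)$, while $\sum_vE_v(f)=-2\mu(Z)\leq0$. Thus $\Delta(Z)\ll(s+\log N)\mu(Z)$ by \eqref{eq:beta} and \eqref{eq:betasum}. Lemma~\ref{lem:A} now gives $N\ll s(s+\log N)$.
\end{proof}

\begin{lemma}[$n$-Point Lemma C]\label{lem:C}
There is a constant $C_3\geq3$ with the following property. Let $X$ have $N\geq48$ points, use frames balanced for $X$, and let $C_3s\leq m\leq N/2$. If $W\subset X$ consists of $m$ points with the largest values of $|h|$, then
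\[ N\,|h|(W)\ll\Delta(W,X\setminus W)+(m+\log N)\mu(X). \]
\end{lemma}

\begin{proof}
Write $\sigma=|h|(W)$ and $\mu=\mu(X)$. Put $t=N/(2m)\geq1$ and $f=t\mathbf 1_W-1$ on $X$. Then $\sum f=-N/2$ and $f^2\leq t^2\mathbf 1_W+1$, and $\sum fh\geq t\sigma/3-\mu$ by \eqref{eq:abs}. So \eqref{eq:energy} gives
\[ \sum_vE_v(f)\leq-\tfrac13Nt\sigma+N\mu+2t^2\sigma+6\mu. \]
The product $f(x)f(y)$ is negative only if exactly one of $x,y$ lies in $W$, and it is then at least $-t$. Hence $\sum_{v\notin S}E_v(f)\geq-2t\Delta(W,X\setminus W)$. By Lemma~\ref{lem:positive} and \eqref{eq:mu},
\[ \sum_{v\in S}E_v(f)\geq-s(3t^2\sigma+9\mu)-D(t^2m+N)(3+\log N)\geq-O\big(st^2\sigma+s\mu+t\mu\log N\big). \]
Combining the three estimates and dividing by $t$, we find
\[ N\sigma\ll\Delta(W,X\setminus W)+(m+\log N)\mu+st\sigma. \]
As $st\leq N/(2C_3)$, the last term is absorbed on the left when $C_3$ is large.
\end{proof}

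\section{Bounds on preperiodic points}\label{sec:bounds}

Theorem~\ref{thm:main} will follow from two propositions. The first is independent of $d$ and settles the case in which $d$ is large compared with $s^2$. The second covers the remaining degrees. In both, the difficulty is to bound the sum $\sum h(\phi(x))$ in Proposition~\ref{prop:det}, because many points may have a common image of very large height.

\begin{proposition}\label{prop:interpolate}
There is a constant $C_4$ such that $\phi$ agrees, at all but at most $C_4s^2$ points of $\PrePer(\phi,K)$, with a possibly constant map $\psi\colon\PP^1\to\PP^1$ over $K$ of degree at most $C_4s^2$.
\end{proposition}

\begin{proof}
Put $\ell=C_2s^2$. We first note that
\begin{equation}\label{eq:dichotomy}
|\Tail(\phi,K)|<\ell\qquad\text{or}\qquad|\Per(\phi,K)|<2\ell.
\end{equation}
Indeed, suppose not, and choose $j\geq1$ with $\phi^{2j}=\phi^j$ on $\PrePer(\phi,K)$. Take a set $A$ of $\ell$ tail points and a set $B$ of $\ell$ periodic points outside $\phi^j(A)$. Then $\Delta(A,B)=0$ by Corollary~\ref{cor:fixed}(2), contrary to Lemma~\ref{lem:B}.

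Let $X=\Per(\phi,K)$ if the first alternative in \eqref{eq:dichotomy} holds, and $X=\PrePer(\phi,K)$ otherwise. Then $\phi(X)\subset X$, and $X$ omits fewer than $\ell$ preperiodic points. If $X$ contains a tail point, it contains fewer than $2\ell$ fixed points.

Let $n=2Ls^2$, where $L$ is a large absolute integer. In particular we require $n\geq4\ell$ and $n\geq C_1s^2$, so that $\sqrt n\geq2s$. The implied constants below do not depend on $L$. It suffices to find forms $U_0,U_1$ over $K$ of degree $n-1$, not both zero, such that $U_0\Phi_0+U_1\Phi_1$ vanishes on $X$. For then $\psi=[-U_1:U_0]$ has degree less than $n$ and agrees with $\phi$ on $X$ away from the fewer than $n$ common zeros of $U_0$ and $U_1$.

Suppose that there are no such forms. Then for $k=1$ and any $a\neq b$, the rows $R(x)$ with $x\in X$ span $K^{2n}$. In particular $|X|\geq2n$.

\textbf{Step 1: Choice of the points.} Among the subsets of $X$ with $n$ points, let $Z_0$ maximize $\mu$. Use frames balanced for $Z_0$ and put $\eta=\mu(Z_0)/n$. By \eqref{eq:mu}, $D\ll\eta$. We claim that
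\begin{equation}\label{eq:top}
|h|(W)\ll n\eta\qquad\text{for every $W\subset X$ with $|W|\leq2n$.}
\end{equation}
By splitting $W$ into four parts we may assume $|W|\leq n/2$. Take $Y\subset Z_0$ with $n/2$ points and a set $Z_1\subset X$ of $n$ points containing $Y\cup W$. Let $h'$ be the height of a system balanced for $Z_1$. By maximality and \eqref{eq:abs}, both $|h|(Z_0)$ and $|h'|(Z_1)$ are at most $3n\eta$. So some three-point set $T\subset Y$ has $|h|(T)+|h'|(T)\leq36\eta$. Lemma~\ref{lem:compare} gives $|h-h'|\ll\eta$ everywhere, and \eqref{eq:top} follows.

Let $a,b$ be two points of $Z_0$ of least height, so that $h(a)+h(b)\leq2\eta$, and take $k=1$. By Lemma~\ref{lem:independent} the set $Z_0$ is independent. Extend it to an independent set $Z\subset X$ of $2n$ points. Then $\mu(Z)\geq\mu(Z_0)=n\eta$.

\textbf{Step 2: The heights of the images.} We claim that
\begin{equation}\label{eq:images}
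\sum_{x\in Z}h^+(\phi(x))\ll n^{3/2}\eta.
\end{equation}
Put $A_w=Z\cap\phi^{-1}(w)$, so that the sum is $\sum_{w\in\phi(Z)}|A_w|h^+(w)$. By \eqref{eq:top}, the points $w$ with $|A_w|<\sqrt n$ contribute $O(n^{3/2}\eta)$. Let $w_1,\dots,w_r$ be the remaining points, if there are any, ordered so that $|A_{w_i}|$ is nonincreasing. Note that $r\leq2\sqrt n$.

For $i\geq2$ choose $w_i'\in\{w_{i-1},w_i\}$ different from $\phi(w_i)$. If $w_1$ is not fixed, put also $w_1'=w_1$. In each case $w_i\notin A_{w_i'}$ and $|A_{w_i'}|\geq|A_{w_i}|\geq2s$. By Lemma~\ref{lem:fibre} and \eqref{eq:top},
\[ \Delta(\{w_i\},A_{w_i'})\leq h(\phi(w_i))+h(w_i')\ll n\eta. \]
Therefore \eqref{eq:onepoint} gives
\[ |A_{w_i}|\,h^+(w_i)\ll n\eta+s|h|(A_{w_i'})+D|A_{w_i'}|. \]
Each fibre occurs at most twice as $A_{w_i'}$. So these terms add up to $O(rn\eta+sn\eta+Dn)=O(n^{3/2}\eta)$. This proves \eqref{eq:images} unless $w_1$ is fixed, and in that case it proves
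\begin{equation}\label{eq:rest}
\sum_{x\in Z\setminus A_{w_1}}h^+(\phi(x))\ll n^{3/2}\eta.
\end{equation}

Suppose then that $w_1$ is fixed. Since $|A_{w_1}|\geq2$, the set $X$ contains a tail point, and so it has fewer than $2\ell\leq n/2$ fixed points. Also $|A_{w_1}|\leq n$ by Lemma~\ref{lem:independent}. Hence the set $B$ of points of $Z\setminus A_{w_1}$ that are not fixed has at least $n/2$ elements. By Corollary~\ref{cor:fixed}(1), together with \eqref{eq:product}, \eqref{eq:top} and \eqref{eq:rest},
\[ \Delta(\{w_1\},B)\leq\sum_{x\in B}\big(h(x)+h(\phi(x))\big)\ll n^{3/2}\eta. \]
Applying \eqref{eq:onepoint} to $w_1$ and $B$ gives $nh^+(w_1)\ll n^{3/2}\eta$. This completes the proof of \eqref{eq:images}.

\textbf{Step 3: Conclusion.} Proposition~\ref{prop:det}, with \eqref{eq:top} and \eqref{eq:images}, gives
\[ \Delta(Z)\ll n^{3/2}\eta+n\eta+sn\eta+n\eta\log2n\ll n^{3/2}\eta. \]
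On the other hand, $n^2\eta\leq n\mu(Z)\ll s\Delta(Z)$ by Lemma~\ref{lem:A}. Since $\eta>0$, it follows that $n\ll s^2$. This is false when $L$ is large enough.
\end{proof}

When $d$ is smaller than $s^2$ the last proposition says nothing, as one may take $\psi=\phi$. In this range we use the determinant with larger values of $k$.

\begin{proposition}\label{prop:linear}
We have $|\PrePer(\phi,K)|\ll d+s^2$.
\end{proposition}

\begin{proof}
We use two large absolute integers $M$ and $L\geq2M^2$, chosen in this order. Until the end of the proof the implied constants depend on neither. If $d<Ls$, replace $\phi$ by its first iterate of degree at least $Ls$. This iterate has degree less than $L^2s^2$ and has the same preperiodic points. So we may assume $d\geq Ls$.

\textbf{Step 1: Periodic points.} Let $X=\Per(\phi,K)$ and suppose that $N=|X|$ is at least $\max\{2d,C_1s^2\}$. Use frames balanced for $X$ and write $\mu=\mu(X)$. Choose distinct $a,b\in X$ with $h(a)+h(b)\leq2\mu/N$. Put $k=\lfloor N/(2d)\rfloor$ and $n=kd$, so that $N/2\leq2n\leq N$.

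By Lemma~\ref{lem:independent}, every $Z\subset X$ with $2n$ points is independent. Since $\phi$ permutes $X$, Proposition~\ref{prop:det}, \eqref{eq:abs} and \eqref{eq:mu} give $\Delta(Z)\ll(k+s+\log N)\mu$. Averaging over $Z$ gives the same estimate for $\Delta(X)$. By Lemma~\ref{lem:A},
\[ N\ll s(k+s+\log N)\leq N/L+s(s+\log N). \]
For large $L$ this forces $N\ll s^2$. In all cases, then,
\begin{equation}\label{eq:per}
|\Per(\phi,K)|\leq C_5(d+s^2),
\end{equation}
where $C_5$ does not depend on $M$ or $L$.

\textbf{Step 2: Tail points.} Take $M\geq\max\{C_1,C_3,C_5\}$, and now put
\[ k=\lceil Ls^2/d\rceil\leq s,\qquad n=kd,\qquad N=2Mn,\qquad m=2Ms. \]
Then $\max\{d,Ls^2\}\leq n\leq d+Ls^2$ and $N/d\leq m\leq d/M$. We shall show that $\phi$ has fewer than $N$ rational preperiodic points, which proves the proposition.

Suppose not. By \eqref{eq:per} there are at most $N$ rational periodic points. Starting from them, adjoin one at a time a tail point whose image is already present. This produces a set $X$ of exactly $N$ points with $\phi(X)\subset X$. Choose the frames, $\mu$, $a$ and $b$ for this set as in Step 1. Let $W\subset X$ consist of $m$ points with the largest values of $|h|$, and put $\sigma=|h|(W)$. Every point has at most $d$ preimages and $N\leq dm$, so
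\[ \sum_{x\in X}|h(\phi(x))|\leq d\sigma,\qquad\sum_{x\in W}|h(\phi(x))|\leq m\sigma. \]

Choose $Z$ uniformly at random among the sets of $2n$ points with $W\subset Z\subset X$, and let $\overline\Delta$ be the expected value of $\Delta(Z)$. A given point of $X\setminus W$ belongs to $Z$ with probability
\[ p=\frac{2n-m}{N-m}\in\Big[\frac1{2M},\frac1M\Big], \]
and two given points of $X$ both belong to $Z$ with probability at least $p^2/2$. Thus
\begin{equation}\label{eq:sample}
\Delta(W,X\setminus W)\leq M\overline\Delta,\qquad\Delta(X)\leq8M^2\overline\Delta.
\end{equation}
The expected value of $k\sum_{x\in Z}h(\phi(x))$ is at most $k(m+pd)\sigma\leq2n\sigma/M=N\sigma/M^2$. Every $Z$ is independent, so Proposition~\ref{prop:det} gives
\begin{equation}\label{eq:mean}
\overline\Delta\ll N\sigma/M^2+(s+\log N)\mu.
\end{equation}
By Lemma~\ref{lem:C}, \eqref{eq:sample} and \eqref{eq:mean},
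\[ N\sigma\ll M\overline\Delta+(m+\log N)\mu\ll N\sigma/M+M(s+\log N)\mu. \]
Fix $M$ so large that the term $N\sigma/M$ is absorbed on the left. Then $N\sigma\ll M(s+\log N)\mu$. Substituting into \eqref{eq:mean} and \eqref{eq:sample} gives $\Delta(X)\ll M^2(s+\log N)\mu$. By Lemma~\ref{lem:A} we get $N\ll M^2s(s+\log N)$, and hence $N\ll M^4s^2$. Since $N\geq2MLs^2$, this is false when $L$ is large enough.
\end{proof}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $d\leq C_4s^2$, then Proposition~\ref{prop:linear} gives $|\PrePer(\phi,K)|\ll s^2$. If $d>C_4s^2$, then the map $\psi$ of Proposition~\ref{prop:interpolate} is different from $\phi$. The two maps therefore agree in at most $d+\deg\psi$ points, and
\[ |\PrePer(\phi,K)|\leq d+2C_4s^2. \]
As $s\leq2|S|$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
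Put $r=C_4s^2$ and $X=\PrePer(\phi,K)$, and assume $|X|>2r^2+3r$. Proposition~\ref{prop:interpolate}, applied to $\phi^j$, gives a map $\psi_j$ of degree at most $r$ that agrees with $\phi^j$ on $X$ outside a set $Y_j$ of at most $r$ points. It suffices to show that $e=\deg\psi_1$ is at most $1$.

Suppose that $e\geq2$. If $\psi_j$ is not constant, then $Y_j\cup Y_{j+1}\cup\psi_j^{-1}(Y_1)$ has at most $r^2+2r$ points. At the other points of $X$, which number more than $r^2+r$, the maps $\psi_{j+1}$ and $\psi_1\circ\psi_j$ agree. Their degrees add up to at most $r^2+r$, so they are equal. By induction $\deg\psi_j=e^j$ for all $j$, contradicting $\deg\psi_j\leq r$.
\end{proof}

\section{Appendix}\label{sec:appendix}

Here we record the function field form of the main theorem and examine how far the bounds could be improved.

\begin{theorem}\label{thm:ff}
Let $K$ be a global function field with constant field $\FF_q$. If $\phi\in K(z)$ has degree $d\geq2$ and potentially good reduction outside a finite set of places $S$, then
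\[ |\PrePer(\phi,K)|\leq d+O(|S|^2+q). \]
\end{theorem}

\begin{proof}
Enlarge $S$ so that it has $s=\max\{|S|,\lceil\sqrt q\rceil\}$ elements. Normalize the absolute values so that the product formula holds, and put $D=0$ and $\eps_v=0$ for all $v$. The preceding arguments apply unchanged, except for the strict positivity in \eqref{eq:mu}. That was used only to cancel $\mu(Z)$, and only for sets $Z$ of at least $C_1s^2>q+1$ points. Suppose that $\mu(Z)=0$. By \eqref{eq:energy}, all $\delta_v$ then vanish on $Z$ in a balanced system. So every cross-ratio of four points of $Z$ is a unit at all places and lies in $\FF_q$. This forces $|Z|\leq q+1$.
\end{proof}

The term $q$ is needed, since all of $\PP^1(\FF_q)$ is preperiodic for $z^2$. For the term in $|S|$ we use the following construction. Let $K$ be $\QQ$ or $\FF_q(t)$, let $S$ contain the infinite place, and write points with coprime coordinates in $\mathbb Z$ or $\FF_q[t]$. Let $A$ and $B$ be sets of $d\geq2$ points each that remain disjoint modulo every prime outside $S$. Choose $a\in A$ and $b\in B$, and put
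\[ \Phi(x)=\Big(\prod_{y\in B}x\wedge y\Big)a+\Big(\prod_{y\in A}x\wedge y\Big)b. \]
Its resultant is $\pm(a\wedge b)^d\prod_{x\in A,\,y\in B}x\wedge y$, which is an $S$-unit. So $\phi$ has degree $d$ and good reduction outside $S$. As $\phi(A)=\{a\}$ and $\phi(B)=\{b\}$, we have
\[ |\PrePer(\phi,K)|-d\geq d. \]

\begin{enumerate}
\item Over $\FF_q(t)$, take $d=\lfloor q^2/2\rfloor$ and choose disjoint $A$ and $B$ among the polynomials of degree at most one. Let $S$ consist of the $q+1$ places of degree one. Then $d\sim|S|^2/2$ as $q\to\infty$, so the term $|S|^2$ in Theorem~\ref{thm:ff} has the optimal order.
\item Over $\QQ$, take $A\cup B=\{1,\dots,2d\}$, and let $S$ consist of the infinite place and the primes below $2d$. By the prime number theorem $d\sim\frac12|S|\log|S|$. So the term $C|S|^2$ in Theorem~\ref{thm:main} cannot be replaced by $o(|S|\log|S|)$.
\item Given $2d$ distinct positive integers, let $A$ consist of half of them and $B$ of the negatives of the others. We may take for $S$ the infinite place and the primes dividing their pairwise sums. So any reduction of the exponent $2$ in Theorem~\ref{thm:main} would also improve the exponent $1/2$ reported in \cite{AB} for the problem of Erd\H{o}s and Tur\'an.
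\end{enumerate}

\end{document}
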